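\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\ol}{\overline}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\ML}{\mathrm{ML}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cone}{cone}
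\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Moving cycles on singular varieties]{A moving lemma for algebraic cycles on singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C25, 14B05, 14E30, 19E15}
\keywords{moving lemma, perversity, log terminal singularities, negative $K$-theory}

\begin{abstract}
We prove a moving lemma which improves the position of algebraic cycles inside the singular locus. On a quasi-projective complex variety with klt singularities, a fixed multiple of every cycle is rationally equivalent to a cycle which meets given subvarieties of codimension at most two properly, and meets the singular locus in codimension at least two. Conversely, this property, imposed on quasi-\'etale neighborhoods, characterizes klt singularities among normal $\bQ$-Gorenstein singularities. The first statement is a case of a moving lemma of arbitrary order, valid in every characteristic under local hypotheses. Over the algebraic closure of a finite field, a multiple of every curve on a normal quasi-projective variety can be moved into the smooth locus.
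\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we extend Chow's moving lemma into the singular locus of an algebraic variety. We combine the localization theorem of Thomason--Trobaugh \cite{TT}, in the motivic form provided by E.~Elmanto and M.~Morrow \cite{EM}, with the minimal model program.

On a smooth quasi-projective variety, every cycle is rationally equivalent to one which meets given subvarieties in the expected dimension \cite{Chow}. On a singular variety, Chow's method and its refinement in \cite{FL} improve intersections only at smooth points. E.~Friedlander and J.~Ross \cite{FR} identify this as the basic obstacle to an algebraic version of intersection homology \cite{GM}. They study cycles whose incidence with the singular strata is bounded by a perversity, and they point out that no technique is available for improving such incidences. In particular, it has not been known which Chow classes contain a cycle of a given perversity.

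Our goal is to supply such a technique and to find the singularities to which it applies. We say that $X$ satisfies the \emph{moving lemma of order $m$} if, given subvarieties $W_1,\dots,W_s$, every $r$-cycle has a positive multiple rationally equivalent to a cycle $\alpha$ with
\begin{equation}\label{eq:order}
\dim(|\alpha|\cap W_j)\ \le\ r-\min(m,\codim W_j),\qquad j=1,\dots,s.
\end{equation}
Order $\dim X$ is Chow's lemma with rational coefficients. Order one holds on every variety, as one sees by moving on an alteration. Order two is the first real condition. On a normal variety it implies that curves can be moved into the smooth locus, and that any cycle can be made to meet a given Weil divisor properly and generically at smooth points.

Our main result is that \emph{the moving lemma of order two characterizes log terminal singularities}. It holds for cycles of all dimensions on every quasi-projective complex variety of klt type, with a multiple depending only on the variety (Theorem \ref{thm:klt}). Conversely, a normal $\bQ$-Gorenstein variety is klt if all its quasi-\'etale neighborhoods satisfy it (Theorem \ref{thm:char}). Order three already fails for factorial terminal singularities, but we give local conditions which guarantee any prescribed order (Theorem \ref{thm:general}).

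Earlier work concerns mainly surfaces and isolated singularities. For a normal surface, order two amounts to $\bQ$-factoriality, and our results reduce to theorems of D.~Mumford, J.~Lipman and M.~Artin \cite{Mum1,Lip,Art}. W.~Fulton observed that classes pulled back from smooth varieties behave well on singular ones \cite{Ful1}. Negative $K$-theory was used to compare perfect complexes and coherent sheaves at isolated singularities by Roberts--Srinivas \cite{RS} and Pavic--Shinder \cite{PS}. Closest to our local calculation is the work of A.~Burke, M.~Popa and W.~Shen \cite{BPS}, who use the minimal model program and \cite{HM} to show that $H^{d+2}_{\cdh}(X,\bQ(2))=0$ for projective $X$ of dimension $d\ge3$ with isolated singularities of klt type. Descending from a resolution one contraction at a time is an idea we take from \cite{GKKP,dFKX}; Z.~Xu has recently used it to produce free rational curves in the smooth locus of a klt Fano variety \cite{Xu}. Ross \cite{Ross} intersects certain cycles which are assumed to be in good position. We treat the complementary problem of putting cycles in good position, and we do not construct the general pairing sought in \cite{FR}.

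The paper is organized as follows.

Section \ref{sec:road} collects the facts about motivic cohomology which we need.

In Section \ref{sec:obs}, we move a cycle by writing its class as a Chern character on a large open set. This gives an exact criterion for a class to contain a cycle of given perversity. The obstructions to enlarging the open set lie in local groups $K_{-1}$. For isolated singularities, their vanishing is necessary and sufficient for the moving lemma to hold \'etale locally.

In Section \ref{sec:general}, we separate the obstructions into a motivic part and a part controlled by Du Bois complexes. We deduce moving lemmas of every order for ordinary singularities of low multiplicity. We also show that over $\ol{\bF}_p$ curves can be moved on all normal quasi-projective varieties.

Section \ref{sec:klt} treats klt singularities, and Section \ref{sec:conv} proves the converse by means of residues of absolute differential forms. We end with examples showing that the results are sharp.

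Throughout, the ground field $k$ is either $\bC$ or an algebraically closed field of positive characteristic. A variety is an integral quasi-projective $k$-scheme, and $X$ is a variety of dimension $d$. Points need not be closed, and a set of negative dimension is empty. We write $A_r(X)$ for the Chow groups \cite{Ful2}. A complex variety $X$ is of \emph{klt type} if $(X,\Delta)$ is klt for some effective $\bQ$-divisor $\Delta$.

\section{Roadmap for cohomology with supports}\label{sec:road}

We use two motivic cohomology theories, always with rational coefficients.

\textbf{The cdh theory.} We write $H^i(Y,n)=H^i_{\cdh}(Y,\bQ(n))$; see \cite{FV,CD}. This theory has long exact sequences for abstract blow-ups, and it vanishes for $i>n+\dim Y$. For a field $L$, we have $H^n(L,n)=K^M_n(L)_\bQ$. Cap product with the fundamental class of a variety maps this theory to higher Chow groups. The map is compatible with supports and localization sequences, satisfies the projection formula, and is an isomorphism for smooth varieties.

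Regular functions $f_1,\dots,f_b$ on $Y$ determine a class $\theta_f\in H^{2b}_{V(f)}(Y,b)$, pulled back from the class of the origin in $\bA^b$. Cap product with $\theta_f$ is the Gysin map of \cite[Ch.~6]{Ful2}.

If $Y\to X$ is a morphism and $F$ is its fiber over a point $z$, then $H^i_F(Y,n)$ denotes the cohomology of $Y\times_X\spec\cO_{X,z}$ with supports in $F$. This includes the notation $H^i_z(X,n)$.

\begin{lemma}\label{lem:van}
If $\dim\cO_{Y,y}\le e$ for all $y\in F$, then $H^i_F(Y,n)=0$ for $i>e+n$.
\end{lemma}

\begin{proof}
The vanishing recalled above, applied to $\spec\cO_{Y,y}$ and its punctured spectrum, gives $H^i_y(Y,n)=0$ for $i>n+\dim\cO_{Y,y}$. Now use the coniveau spectral sequence.
\end{proof}

For a scheme $F$ of finite type over a field, let $F_{(i)}$ be the set of its points of dimension $i$, and put
$$A_0(F,K_j)=\coker\Big(\bigoplus_{x\in F_{(1)}}K^M_{j+1}(k(x))_\bQ\to\bigoplus_{y\in F_{(0)}}K^M_j(k(y))_\bQ\Big).$$
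This is the rational higher Chow group $CH_{-j}(F,j)$, and it is zero for $j<0$. Let $Y$ be a variety and $F$ a fiber as above, so that the closed points of $F$ have codimension $e=\dim Y-\dim\ol{\{z\}}$ in $Y$. Cap product in the top degree allowed by Lemma \ref{lem:van} is a map
\begin{equation}\label{eq:top}
T(Y,F):=\bigoplus_n H^{e+n}_F(Y,n)\ \longrightarrow\ \bigoplus_n A_0(F,K_{n-e}).
\end{equation}

\textbf{The Elmanto--Morrow theory.} We use the following results from \cite[Thm.~1.1, \S\S1.1--1.2]{EM}. There are Nisnevich sheaves of complexes $\bQ(n)^{\mot}$ which commute with filtered colimits of rings. Their cohomology groups are Adams eigenspaces:
$$H^i_{\mot}(Y,n)\ \cong\ K_{2n-i}(Y)^{(n)}_\bQ .$$
The natural map to the cdh theory is an isomorphism if $Y$ is regular or has positive characteristic. In characteristic zero there is a distinguished triangle, refining \cite{CHSW},
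\begin{equation}\label{eq:EM}
\bQ(n)^{\mot}\to\bQ(n)^{\cdh}\to\cone\big(L\Omega^{<n}_{-/\bQ}\to R\Gamma_{\cdh}(-,\Omega^{<n}_{-/\bQ})\big)[-1].
\end{equation}

\begin{defn}
The \emph{obstruction group} of weight $n$ at $z\in X$ is
$$O^n_z(X)=H^{2n+1}_{\mot,z}(X,n).$$
\end{defn}

This is the weight $n$ part of $K_{-1}(\cO_{X,z}\text{ on }z)_\bQ$. It vanishes at smooth points.

\section{Obstructions to moving}\label{sec:obs}

We write $\ML_m$ for the moving lemma of order $m$, as formulated in \eqref{eq:order}.

\begin{defn}
A class $\gamma\in A_{d-n}(X)$ is \emph{characteristic} on an open set $V\subset X$ if there is $\xi\in K_0(V)_\bQ$ such that $\gamma|_V=\ch_n(\xi)\cap[V]$ in $A_{d-n}(V)_\bQ$.
\end{defn}

\begin{lemma}\label{lem:kleiman}
Suppose $\gamma\in A_r(X)$ is characteristic on $V=X-B$, where $B$ is closed and $\dim B<r$. Then there is an integer $N>0$ such that, for any subvarieties $W_1,\dots,W_s$, the class $N\gamma$ contains a cycle $\alpha$ with
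$$\dim(|\alpha|\cap W_j\cap V)\le r-\codim W_j\quad\text{for all }j.$$
In particular, $\alpha$ satisfies \eqref{eq:order} if $\dim B\le r-m$.
\end{lemma}

\begin{proof}
Every vector bundle on $V$ is globally generated after a twist by a very ample line bundle. Hence $\xi$ is pulled back along a morphism $f:V\to G$ to a product of Grassmannians. For some $N>0$ we therefore have $N\gamma|_V=f^*[\sigma]\cap[V]$ in $A_r(V)$, where $\sigma$ is an integral cycle of codimension $n=d-r$ on $G$.

Replace $\sigma$ by a general translate. By Kleiman's theorem \cite{Kle}, the set $f^{-1}|\sigma|\cap W_j$ then has dimension at most $\dim W_j-n=r-\codim W_j$. The class $f^*[\sigma]\cap[V]$ is represented by a cycle supported on $f^{-1}|\sigma|$ \cite[\S8.1]{Ful2}. Let $\alpha$ be its closure. Since $\dim B<r$, the restriction $A_r(X)\to A_r(V)$ is injective, so $\alpha$ represents $N\gamma$.
\end{proof}

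\textbf{Cycles of given perversity.} As in \cite{FR}, a stratification consists of closed sets $X\supset X^1\supset\dots\supset X^d$ with $\codim X^i\ge i$; we require $X_{\sing}\subset X^1$. A perversity $\ol p$ is a sequence with $p_1=0$ and $p_{i+1}-p_i\in\{0,1\}$. An $r$-cycle has perversity $\ol p$ if its support meets each $X^i$ in dimension at most $r-i+p_i$. These cycles generate the group $A_{r,\ol p}(X)$ of \cite{FR}, which maps to $A_r(X)$.

\begin{prop}\label{prop:perv}
A class $\gamma\in A_r(X)$ has a positive multiple in the image of $A_{r,\ol p}(X)$ if and only if it is characteristic outside a closed set $B\subset X^1$ with $\dim(B\cap X^i)\le r-i+p_i$ for all $i$.
\end{prop}

\begin{proof}
Such a set $B$ has dimension less than $r$, so the condition is sufficient by Lemma \ref{lem:kleiman}. Conversely, let $\alpha=\sum a_j[Z_j]$ have perversity $\ol p$, and put $B=|\alpha|\cap X^1$. The sheaves $\cO_{Z_j}$ are perfect on $X-B$, and we may take $\xi=\sum a_j[\cO_{Z_j}]$.
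\end{proof}

\textbf{Extending over a point.} The problem is thus to make $B$ small.

\begin{thm}\label{thm:extend}
Let $n,m\ge1$, and suppose $O^n_z(X)=0$ for all points $z$ of codimension less than $n+m$. Then every $\gamma\in A_{d-n}(X)$ is characteristic outside a closed set of codimension at least $n+m$. If the hypothesis holds for all $n\ge1$, then $X$ satisfies $\ML_m$.
\end{thm}

\begin{proof}
Choose a minimal closed set $B$ such that $\gamma$ is characteristic on $V=X-B$, allowing $V=\emptyset$. Write $\gamma|_V=\ch_n(\xi)\cap[V]$. Since $\ch_n$ kills the other Adams eigenspaces, we may assume $\xi\in H^{2n}_{\mot}(V,n)$.

Suppose $B$ has a generic point $z$ of codimension $h<n+m$. Let $U$ be an open neighborhood of $z$ such that $Z=U\cap B$ is irreducible, and put $V'=V\cup U$. By excision, the obstruction to extending $\xi$ to $V'$ lies in $H^{2n+1}_{\mot,Z}(U,n)$. The colimit of these groups over $U$ is $O^n_z(X)=0$. Hence, for small $U$, the class $\xi$ extends to a class $\xi'$ on $V'$. The difference
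$$\gamma|_{V'}-\ch_n(\xi')\cap[V']$$
vanishes on $V$, so it is represented by a $(d-n)$-cycle $\delta$ on $Z$ with rational coefficients.

If $h>n$, then $\delta=0$. If $h<n$, then $z\notin|\delta|$, and we remove $|\delta|$ from $U$. If $h=n$, then $\delta$ is a multiple of $[Z]$. In this case shrink $U$ so that $Z$ is the zero set of a system of parameters $f$ of $\cO_{X,z}$. The Koszul complex of $f$ extends by zero to a perfect complex on $V'$. Its $n$-th Chern character takes $[V']$ to $e(f)[Z]$, where $e(f)>0$ is the multiplicity \cite[Ch.~18]{Ful2}. We add the appropriate rational multiple of this complex to $\xi'$.

In each case $\gamma$ is characteristic on an open set containing $V$ and $z$, contrary to the choice of $B$. The last assertion follows from Lemma \ref{lem:kleiman}.
\end{proof}

For isolated singularities the hypothesis is also necessary.

\begin{prop}\label{prop:isolated}
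Let $X$ have isolated singularities, and let $m\le d$. Then every variety \'etale over $X$ satisfies $\ML_m$ if and only if $O^n_z(X)=0$ for all $z\in X_{\sing}$ and all $n>d-m$.
\end{prop}

\begin{proof}
By Nisnevich excision, the obstruction groups at a closed point do not change in an \'etale neighborhood. So the condition is sufficient by Theorem \ref{thm:extend}.

Conversely, let $o\in O^n_z(X)$. The group $K_{-1}$ of a henselian local ring is zero \cite[Thm.~3.7]{Dri}. Hence there is an \'etale neighborhood $(V,v)$ of $z$, smooth away from $v$, on which $o$ is the boundary of a class
$$\xi\in H^{2n}_{\mot}(V-v,n)=A_{d-n}(V-v)_\bQ .$$
Since $d-n<m$, the moving lemma on $V$ represents $\xi$ by a cycle whose closure misses $v$. Then $\xi$ vanishes on a punctured neighborhood of $v$, and $o=0$.
\end{proof}

\section{Moving theorems}\label{sec:general}

For a complex variety, let $\DB^i_X$ be the $i$-th Du Bois complex. It has coherent cohomology sheaves and computes the cdh cohomology of $\Omega^i_{-/\bC}$ \cite{HJ}.

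\begin{thm}\label{thm:general}
Let $m\ge2$. Assume that
\begin{enumerate}
\item $H^{2n+1}_z(X,n)=0$ for all $n\ge1$ and all $z\in X$ with $n<\codim z<n+m$.
\end{enumerate}
If $k=\bC$, assume also that
\begin{enumerate}
\item[(2)] $\codim X_{\sing}\ge m$, and $\cH^a\DB^i_X=0$ for $a>0$ and $i\le m-2$.
\end{enumerate}
Then every class in $A_r(X)$ is characteristic outside a closed set of dimension at most $r-m$, and $X$ satisfies $\ML_m$.
\end{thm}

The vanishing in (2) is the pre-$(m-2)$-Du Bois condition of \cite{SVV}. We first show that it controls the Du Bois complexes of all degrees.

\begin{lemma}\label{lem:DB}
Condition \textup{(2)} implies $\dim\supp\cH^a\DB^i_X\le d-m-a$ for all $a\ge1$ and all $i$.
\end{lemma}

\begin{proof}
We use induction on $d$. If $d<m$, then $X$ is smooth, so assume $d\ge m$.

Suppose first that $a>d-m$. The sheaf vanishes for $i\le m-2$ by hypothesis, and for $a+i>d$ by Steenbrink's theorem \cite{Ste}. The only remaining case is $(i,a)=(m-1,d-m+1)$, where vanishing is \cite[Prop.~C]{PSV}. Indeed, the total Du Bois complex resolves $\bC$ in the analytic topology, and the vanishings just mentioned leave no differential entering or leaving this term in its spectral sequence.

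Now let $a\le d-m$. A general hyperplane section $H$ again satisfies (2), and there is a distinguished triangle
$$\DB^{i-1}_H(-H)\to\DB^i_X\otimes^L\cO_H\to\DB^i_H ;$$
see \cite{SVV} for both facts. Since $H$ is general, the cohomology sheaves of the middle term are the restrictions $(\cH^a\DB^i_X)|_H$. By induction, their supports have dimension at most $d-1-m-a$. The assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $z$ have codimension $h<n+m$. By Theorem \ref{thm:extend}, it suffices to show $O^n_z(X)=0$. We have $H^{2n+1}_z(X,n)=0$, by (1) if $h>n$ and by Lemma \ref{lem:van} otherwise. This completes the proof in positive characteristic.

Let $k=\bC$, and put $C^j=\cone(\wedge^jL_{X/\bC}\to\DB^j_X)$, where $L_{X/\bC}$ is the cotangent complex. The sheaf $\cH^aC^j$ is coherent, and its support has codimension at least $m+a$. For $a\ge1$ this is Lemma \ref{lem:DB}. For $a\le0$ it holds because the support lies in $X_{\sing}$. Grothendieck's vanishing theorem gives $H^b_z(\cH^aC^j)=0$ for $b>h-m-a$. Therefore
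\begin{equation}\label{eq:C}
H^q_z(C^j)=0\qquad\text{for }q>h-m .
\end{equation}

Filter the third term of \eqref{eq:EM} by the Hodge filtration, and then by the number of factors coming from $\Omega^1_{\bC/\bQ}$. This is a finite filtration with graded pieces
$$C^j\otimes_\bC\Omega^{i-j}_{\bC/\bQ}\,[-i-1],\qquad 0\le j\le i\le n-1 .$$
Since $2n-i-1\ge n>h-m$, the group $H^{2n}_z$ of each piece vanishes by \eqref{eq:C}. Thus $O^n_z(X)$ injects into $H^{2n+1}_z(X,n)=0$.
\end{proof}

\textbf{Ordinary singularities.} Our first application gives moving lemmas of every order, with singular loci of any dimension.

\begin{cor}\label{cor:ordinary}
Let $X$ be a hypersurface in a smooth complex variety. Suppose that $Z=X_{\sing}$ is smooth of codimension $c$ in $X$, that $X$ has multiplicity $\mu\ge3$ along $Z$, and that all fibers of the projectivized normal cone of $Z$ in $X$ are smooth hypersurfaces of degree $\mu$ in $\bP^c$. If $m\ge2$ and $\binom{\mu+m-2}{m-1}\le c$, then $X$ satisfies $\ML_m$.
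\end{cor}

\begin{proof}
The inequality implies $c\ge m$ and $c+1\ge(m-1)\mu$. Blowing up $Z$ in the ambient variety gives a log resolution, so the minimal exponent of $X$ is at least $(c+1)/\mu\ge m-1$ \cite{MP}. Condition (2) follows by \cite[Thm.~1.1]{MOPW}.

Let $Y$ be the blow-up of $X$ along $Z$, with exceptional divisor $E$. Let $F$ be the fiber over a point $z\in Z$ of codimension $n+j$ in $X$, where $0<j<m$. Since $Y$, $Z$ and $E$ are smooth, the blow-up sequence presents $H^{2n+1}_z(X,n)$ as a quotient of the cokernel of $H^{2n}_F(Y,n)\to H^{2n}_F(E,n)$. Up to sign, this map is intersection with a hyperplane,
$$A_j(F)_\bQ\to A_{j-1}(F)_\bQ .$$
By \cite[Thm.~4.6]{ELV}, our inequality gives $A_i(F)_\bQ=\bQ$ for $i\le m-2$. As $j\le\dim F$, the map is surjective, and (1) holds.
\end{proof}

\textbf{Finite fields.} Normal surfaces over $\ol\bF_p$ are $\bQ$-factorial \cite{Art}. Read as a statement about curves, this remains true in all dimensions.

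\begin{thm}\label{thm:finite}
Let $X$ be a normal variety over $\ol\bF_p$. Every class in $A_1(X)$ is characteristic on $X$. In particular, every curve has a positive multiple which is rationally equivalent to a cycle disjoint from $X_{\sing}$.
\end{thm}

\begin{proof}
We may assume $e=d-1\ge1$. By Theorem \ref{thm:extend} and Lemma \ref{lem:van}, it suffices to prove $H^{2e+1}_z(X,e)=0$ for closed points $z$ of $Z=X_{\sing}$. This group is a quotient of the relative group $H^{2e+1}_z(X,Z;e)$.

Choose a projective alteration $\pi:Y\to X$ such that $Y$ is smooth and $E=\pi^{-1}(Z)$ is a strict normal crossing divisor \cite{dJ}. Let $F=\pi^{-1}(z)$. Over $X-Z$, the trace makes the unit motive a summand of $\pi_*\bQ$. Extending by zero, we see that the relative group is a summand of
$$H^{2e+1}_F(Y,E;e)=\coker\big(A_1(F)_\bQ\to H^{2e}_F(E,e)\big).$$
If $E_I$ is an intersection of $a+1\ge2$ components of $E$, then
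$$H^{2e-a}_F(E_I,e)=A_0(F\cap E_I,K_a)=0,$$
because $\ol\bF_p^{\,*}$ is torsion. By the Mayer--Vietoris spectral sequence, $H^{2e}_F(E,e)$ therefore injects into $\bigoplus_iA_0(F\cap E_i)_\bQ$. Points of Jacobians over $\ol\bF_p$ are torsion, so this sum has one copy of $\bQ$ for each connected component of each $F\cap E_i$.

Let $S$ be the henselization of $X$ at $z$. These connected components correspond to the prime components $D_\lambda$ of $E\times_XS$, and the map from $A_1(F)_\bQ$ sends a curve $C$ to the collection of numbers $D_\lambda\cdot C$. Since $\codim Z\ge2$, the $D_\lambda$ are exceptional over the Stein factorization of $Y\times_XS\to S$. By the negativity lemma, no nonzero combination of them is numerically trivial on the closed fiber $F$. So the map is surjective and the cokernel vanishes.
\end{proof}

\section{Log terminal singularities}\label{sec:klt}

For the rest of the paper, $k=\bC$.

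\begin{thm}\label{thm:klt}
Let $X$ be of klt type. Every class in $A_r(X)$ is characteristic outside a closed set of dimension at most $r-2$. Moreover, there is an integer $N>0$, depending only on $X$, with the following property. For every $r$-cycle $\gamma$ and all subvarieties $W_1,\dots,W_s$, the cycle $N\gamma$ is rationally equivalent to a cycle $\alpha$ with
$$\dim(|\alpha|\cap W_j)\le r-\min(2,\codim W_j)\quad\text{for all }j.$$
\end{thm}

We record two consequences before turning to the proof.

\begin{cor}\label{cor:klt}
Let $X$ be of klt type.
\begin{enumerate}
\item For every stratification and the perversity $p_i=\max(0,i-2)$, the cokernel of $A_{r,\ol p}(X)\to A_r(X)$ is killed by $N$.
\item If $X$ is a $\bQ$-factorial threefold, then Chow's moving lemma holds on $X$ with rational coefficients.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), let the $W_j$ be the components of the $X^i$. In (2), every class is characteristic on all of $X$: by the theorem if $r\le1$, and by $\bQ$-factoriality if $r=2$. Apply Lemma \ref{lem:kleiman}.
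\end{proof}

The main step is the following local form of Poincar\'e duality. We need it only in weight $\codim z-1$, but the induction requires all weights.

\begin{prop}\label{prop:top}
If $X$ is of klt type and $z\in X$, then the map \eqref{eq:top},
$$T(X,z)\to K^M_*(k(z))_\bQ,$$
is an isomorphism.
\end{prop}

\begin{lemma}\label{lem:fiber}
Let $Y\to Y'$ be a proper morphism of varieties, and let $G$ be a nonempty fiber, lying over $t\in Y'$.
\begin{enumerate}
\item If $T(Y,y)\to K^M_*(k(y))_\bQ$ is an isomorphism for every closed point $y$ of $G$, then $T(Y,G)\to A_0(G,K_*)$ is an isomorphism.
\item If $G$ is geometrically rationally chain connected, then the norm map $A_0(G,K_*)\to K^M_*(k(t))_\bQ$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The coniveau spectral sequence and Lemma \ref{lem:van} give a presentation
\begin{equation}\label{eq:pres}
\bigoplus_{x\in G_{(1)}}T(Y,x)\to\bigoplus_{y\in G_{(0)}}T(Y,y)\to T(Y,G)\to0,
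\end{equation}
which maps to the presentation of $A_0(G,K_*)$. For any point $x$, the map $T(Y,x)\to K^M_*(k(x))_\bQ$ is surjective. Indeed, let $f$ be a system of parameters and $u_1,\dots,u_j$ units of $\cO_{Y,x}$. Then $\theta_f\cdot\{u_1,\dots,u_j\}$ maps to $\pm e(f)\{\ol u_1,\dots,\ol u_j\}$. This proves (1).

For (2), a transfer argument allows us to pass to the algebraic closure of $k(t)$. Then $A_0(G,K_*)$ is generated over the Milnor $K$-theory of the base field by the classes of points, and these classes are all equal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:top}]
We argue by induction on $h=\codim z$, for all varieties of klt type at once. The case $h=0$ is the equality $H^n(L,n)=K^M_n(L)_\bQ$. We shall use the theorem of Hacon and McKernan \cite{HM} that the geometric fibers of a proper birational morphism onto a variety of klt type are rationally chain connected.

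For a projective birational model $Y\to X$, let $F$ denote the fiber over $z$. Composing \eqref{eq:top} with the norm gives
$$\deg_Y:T(Y,F)\to K^M_*(k(z))_\bQ .$$
By the projection formula, these maps are compatible with pull-back between models. If $Y$ is smooth, then $\deg_Y$ is an isomorphism by Lemma \ref{lem:fiber}. It suffices to connect $X$ to a smooth model by morphisms which induce isomorphisms on $T$.

\emph{Step 1: the models.} Choose $\Delta$ with $(X,\Delta)$ klt. Let $\pi:Y_0\to X$ be a projective log resolution with exceptional divisors $E_i$, and put $\Delta_0=\pi^{-1}_*\Delta+\sum E_i$. Over $X$ we have
$$K_{Y_0}+\Delta_0\sim_\bQ A=\sum a_iE_i,\qquad a_i>0 .$$
For small $\epsilon>0$, the pair $(Y_0,\Delta_0-\epsilon A)$ is klt, and its log canonical divisor is equivalent over $X$ to $(1-\epsilon)A$. By \cite[Cor.~1.4.2]{BCHM}, it has a terminating minimal model program over $X$,
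$$Y_0\dashrightarrow Y_1\dashrightarrow\dots\dashrightarrow Y_l .$$
The transform of $A$ on $Y_l$ is nef, effective and exceptional, hence zero. Thus $Y_l\to X$ is small.

This is also a minimal model program for $(Y_0,\Delta_0)$, so the pairs $(Y_i,\Delta_i)$ are $\bQ$-factorial and dlt. A divisor $E\subset Y_i$ contracted by the program has coefficient one in $\Delta_i$. Hence $E$ is normal and $(Y_i,E)$ is plt \cite[2.39, 5.51, 5.52]{KM}. By adjunction, $E$ is of klt type.

\emph{Step 2: small morphisms.} Let $g:Y\to Y'$ be a morphism of normal models, with fibers $F$ and $F'$ over $z$. Let $E$ be its exceptional locus and $B=g(E)$. Since $\codim B\ge2$, Lemma \ref{lem:van} reduces the blow-up sequence to
\begin{equation}\label{eq:blow}
H^{h+n-1}_F(Y,n)\to H^{h+n-1}_{F\cap E}(E,n)\to H^{h+n}_{F'}(Y',n)\to H^{h+n}_F(Y,n)\to0 .
\end{equation}
If $g$ is small, the second term vanishes too. This takes care of both sides of each flip, and of $Y_l\to X$.

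\emph{Step 3: divisorial contractions.} Let $g$ be a divisorial contraction of the program. Then $E$ is a prime $\bQ$-Cartier divisor and $-E$ is $g$-ample. Put $e=h-1$. We must show that the first map in \eqref{eq:blow} is surjective.

The sum of its targets over $n$ is $T(E,F\cap E)$. By \eqref{eq:pres}, this is generated by the images of the groups $T(E,G)$, where $G=g^{-1}(t)$ and $t$ is a closed point of $F'\cap B$. The closed points of $G$ have codimension $e<h$ in $E$, and $G$ is geometrically rationally chain connected. By induction and Lemma \ref{lem:fiber},
\begin{equation}\label{eq:TE}
T(E,G)\ \cong\ K^M_*(k(t))_\bQ .
\end{equation}

Let $b=\dim\cO_{B,t}$, so that $e-b=\dim E-\dim B\ge1$. Choose $f_1,\dots,f_b\in\cO_{Y',t}$ restricting to a system of parameters of $\cO_{B,t}$. Being $\bQ$-Cartier, $E$ has a class $[E]\in H^2_E(Y,1)$. Since $E\cap g^{-1}V(f)=G$, we obtain
$$\eta=(-[E])^{e-b}\cdot g^*\theta_f\ \in\ H^{2e}_G(Y,e).$$
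Gysin maps commute with proper push-forward. The image of $\eta|_E$ under \eqref{eq:TE} is therefore the product of the multiplicity of $f$ in $\cO_{B,t}$ and the degree of $-E$ on the generic fiber of $E\to B$. Both numbers are positive.

Multiplying $\eta$ by symbols in units of $\cO_{Y',t}$, we see that all of $T(E,G)$ comes from classes on $Y$ with supports in $G\subset F$. This is the required surjectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:klt}]
We apply Theorem \ref{thm:general} with $m=2$. In condition (1) we have $\codim z=n+1$. The group in question is the component of $T(X,z)$ corresponding to $K^M_{-1}=0$, so it vanishes by Proposition \ref{prop:top}. Condition (2) holds because $X$ is normal with rational singularities \cite[5.22]{KM}, and rational singularities are Du Bois \cite{Kov}. This proves the first assertion, and with it $\ML_2$.

To obtain a uniform multiple, we move a single correspondence. Let $\pi:Y\to X$ be a projective resolution, and let $P$ be a smooth projective compactification of $Y$. The graph $\Gamma_0$ of $\pi$ is closed in $P\times X$, which is of klt type. By the first assertion and Lemma \ref{lem:kleiman}, there is $N_1>0$, independent of the $W_j$, such that $N_1\Gamma_0$ is rationally equivalent to a cycle $\Gamma$ with
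$$\dim\big(|\Gamma|\cap(P\times W_j)\big)\le d-\min(2,\codim W_j).$$

Next, partition $X$ into finitely many locally closed subvarieties over each of which $\pi$ has a finite \'etale multisection. If $N_2$ is the product of the degrees, then $N_2\gamma=\pi_*(\beta|_Y)$ for some $r$-cycle $\beta$ on $P$. Thus $N_1N_2\gamma$ is rationally equivalent to $\Gamma_*\beta$.

Using Chow's lemma on $P$, move $\beta$ so that it meets properly the finitely many locally closed sets over which the maps $|\Gamma|\cap(P\times W_j)\to P$ have constant fiber dimension. Then
$$\dim\big(|\Gamma|\cap(|\beta|\times W_j)\big)\le r-\min(2,\codim W_j).$$
The class $\Gamma_*\beta$ is represented by a cycle $\alpha$ supported on the projection of $|\Gamma|\cap(|\beta|\times X)$. This cycle has the required position, so we may take $N=N_1N_2$.
\end{proof}

\section{Residues and the converse}\label{sec:conv}

We call a morphism of normal varieties \emph{quasi-\'etale} if it is quasi-finite and \'etale in codimension one. It need not be surjective.

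\begin{thm}\label{thm:char}
Let $X$ be a normal complex variety.
\begin{enumerate}
\item Suppose $K_X$ is $\bQ$-Cartier. Then $X$ is klt if and only if every normal variety quasi-\'etale over $X$ satisfies $\ML_2$.
\item Suppose $K_X$ is Cartier. Then $X$ has canonical singularities if and only if every variety \'etale over $X$ satisfies $\ML_2$.
\item If $X$ is Cohen--Macaulay and every variety \'etale over $X$ satisfies $\ML_2$, then $X$ has rational singularities.
\end{enumerate}
\end{thm}

The proof rests on a local analogue of Mumford's theorem on zero-cycles \cite{Mum2}. Absolute differential forms are used to detect cycles in the same spirit in \cite{GG}.

\begin{prop}\label{prop:res}
Let $X$ be normal, with resolution $\pi:Y\to X$. If every variety \'etale over $X$ satisfies $\ML_2$, then $\pi_*\omega_Y=\omega_X$.
\end{prop}

\begin{proof}
Suppose not. After shrinking $X$, there is a section $\omega$ of $\omega_X$ whose polar divisor on $Y$ is nonempty and has irreducible image $W\subset X$. Let $z$ be the generic point of $W$, of codimension $h\ge2$. Let $E$ be a polar component dominating $W$, along which $\omega$ has a pole of order $a\ge1$. Shrinking further, choose regular functions $s_1,\dots,s_{d-h}$ on $X$ which give a transcendence basis of $\bC(z)$. All these data descend to a countable algebraically closed subfield $k_0\subset\bC$. We denote the models by $X_0$, $Y_0$, $W_0$.

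Let $L$ be an algebraic closure of $\bC(s_1,\dots,s_{d-h})$, and put $X_L=X\times_{\bA^{d-h}}\spec L$. The preimage of $W$ in $X_L$ is finite. The henselization of $X_L$ at any point of this preimage is a strict henselization $R$ of $\cO_{X,z}$.

\emph{Step 1: the group $A_1(R)$ is torsion.} It is the colimit of the groups $A_1(\cO_{U,u})$, for $U$ \'etale over $X$ and $u$ lying over $z$. A curve in $\spec\cO_{U,u}$ has a closure of dimension $\dim W+1$ in $U$. By $\ML_2$, a multiple of this closure is equivalent to a cycle meeting $\ol{\{u\}}$ in dimension less than $\dim W$. Such a cycle does not contain $u$.

\emph{Step 2: a residue invariant.} Given $\spec K\to X_0$ with $K$ a field, let $\omega_K\in\Omega^d_{K/k_0}$ be the pull-back of $\omega$ if the map is dominant, and zero otherwise. These forms are compatible with specialization away from $W_0$, in the following sense. If $\cO$ is a discrete valuation ring with fraction field $K$ and residue field $\kappa$, and $\spec\cO$ maps to $X_0-W_0$, then $\omega_K$ is regular on $\cO$ and restricts to $\omega_\kappa$. In the dominant case, lift the map to $Y_0$, where it avoids the poles of $\omega$, and note that a $d$-form vanishes on every proper subvariety of $Y_0$. In the other case both forms are zero.

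If $K$ is a function field of transcendence degree $j$ over $L$, the filtration by the number of factors from $\Omega^1_{L/k_0}$ gives a canonical surjection
\begin{equation}\label{eq:proj}
\Omega^i_{K/k_0}\to\Omega^j_{K/L}\otimes_L\Omega^{i-j}_{L/k_0}.
\end{equation}
Let $(V,v)$ be an \'etale neighborhood of a point of $X_L$ over $W$, and let $C\subset V$ be a curve. By \eqref{eq:proj}, the form $\omega_{L(C)}$ gives a rational one-form on $C$ with coefficients in $\Omega^{d-1}_{L/k_0}$. Define
$$\rho(C)\in\Omega^{d-1}_{L/k_0}$$
to be the sum of its residues over the branches of $C$ at $v$. This is compatible with passing to smaller \'etale neighborhoods.

We claim that $\rho$ respects rational equivalence. Let $\Sigma$ be the normalization of a surface in $V$, and let $f\in L(\Sigma)^*$. Applying \eqref{eq:proj} to $d\log f\wedge\omega_{L(\Sigma)}$ gives a rational two-form $\phi$ on $\Sigma$ with coefficients in $\Omega^{d-1}_{L/k_0}$. No curve $D\subset\Sigma$ maps into $W_0$. By the specialization property, $\phi$ has at most a logarithmic pole along $D$, and its residue is the image of $\ord_D(f)\,\omega_{L(D)}$ under \eqref{eq:proj}. The Parshin--Lomadze reciprocity law \cite[\S4.2]{Yek} says that the iterated residues of a rational two-form along all curve branches through a point of a surface add up to zero. Summing over the points of $\Sigma$ above $v$ gives $\rho(\operatorname{div}f)=0$.

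Thus $\rho$ is a homomorphism from $A_1(R)$ to a $\bQ$-vector space. By Step 1 it is zero.

\emph{Step 3: a curve with nonzero residue.} Near the generic point of $E$, choose \'etale coordinates $x,y_2,\dots,y_h,s_1,\dots,s_{d-h}$ defined over $k_0$, with $E=\{x=0\}$. Then
$$\omega=u\,x^{-a}\,dx\wedge dy_2\wedge\dots\wedge dy_h\wedge ds,$$
where $u$ is a unit and $ds=ds_1\wedge\dots\wedge ds_{d-h}$. Choose $c,c_2,\dots,c_h\in\bC$ algebraically independent over $k_0$, and consider the curve in $Y\times_XX_L$ given by
$$y_2=c_2+cx^{a-1},\qquad y_i=c_i\quad(3\le i\le h).$$
It has a branch through a point of $E$, with local parameter $x$. The branch dominates $Y_0$, so it maps birationally to a branch of a curve in $X_L$ through a point over $W$. In a suitable \'etale neighborhood $(V,v)$, this is the only branch at $v$ of a curve $C$. Expand $u=\sum u_ix^i\in L[[x]]$ along the branch. Then
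$$\rho(C)=(u_{a-1}\,dc_2+u_0\,dc)\wedge dc_3\wedge\dots\wedge dc_h\wedge ds .$$
Since $u_0\neq0$ and the elements $c$, $c_i$, $s_j$ are algebraically independent over $k_0$, this is not zero. This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
A normal variety quasi-\'etale over a klt variety is klt, by the discrepancy calculation of \cite[5.20]{KM}. So the forward implications in (1) and (2) follow from Theorem \ref{thm:klt}.

If $K_X$ is Cartier, the equality $\pi_*\omega_Y=\omega_X$ means that $X$ is canonical. If $X$ is Cohen--Macaulay, it means that $X$ has rational singularities \cite[5.12]{KM}. Hence Proposition \ref{prop:res} gives (2) and (3). For the remaining implication in (1), apply (2) to the local index one covers of $X$. They are canonical, so $X$ is klt \cite[5.21]{KM}.
\end{proof}

\begin{ex}\label{ex:cones}
Let $X$ be the projective cone over a smooth projective variety $E$ with hyperplane class $H$. The complement of the vertex is the total space of $\cO_E(1)$, so $A_j(X)\cong A_{j-1}(E)$ for $j\ge1$. A cycle which misses the vertex can be scaled into the zero section. Hence the classes which can be moved off the vertex are exactly those in $H\cdot A_j(E)$.

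If $E$ is a conic, a ruling cannot be moved off the vertex, although twice a ruling can. So the integer $N$ in Theorem \ref{thm:klt} is needed.

If $E$ is a plane cubic, then $X$ is log canonical and $\ML_2$ fails.

If $E=\bP^1\times\bP^1\subset\bP^3$, we obtain the example of Zobel studied in \cite{FR}. It is terminal, and no multiple of a plane through the vertex can be moved off it. So $\ML_3$ fails.

If $E$ is a cubic threefold, then $X$ is terminal and factorial. Here $A_2(E)$ is generated by $H$, while $A_1(E)$ contains the intermediate Jacobian. Again $\ML_3$ fails.
\end{ex}

\begin{ex}
The surface $x^2+y^3+z^7=0$ has a resolution whose exceptional divisor is a tree of smooth rational curves with normal crossings. The intersection matrix is nondegenerate, so condition (1) of Theorem \ref{thm:general} holds for $m=2$ on every \'etale neighborhood. The singularity is not rational, so $\ML_2$ fails on one of them by Theorem \ref{thm:char}. Thus condition (2) cannot be omitted in characteristic zero.
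\end{ex}

\begin{remark}
We do not know whether $\ML_2$ holds for all rational singularities. By Example \ref{ex:cones}, this would imply $A_0(E)_\bQ=H\cdot A_1(E)_\bQ$ whenever $H^i(E,\cO_E)=0$ for all $i>0$, as predicted by the generalized Bloch conjecture.
\end{remark}

\end{document}
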